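\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Frobenius direct images on flag varieties\\ and nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cV{{\mathcal V}}
\def\cC{{\mathcal C}}
\def\fS{{\mathfrak S}}
\def\ot{\otimes}
\def\Hom{\mathrm{Hom}}
\def\ind{\mathrm{ind}}
\def\St{\mathrm{St}}

\begin{document}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $R$ be a reduced, finitely generated, positively graded $k$-algebra. Following Smith and Van den Bergh [S-V], one says that $R$ has {\em finite F-representation type} (FFRT) if, up to isomorphism and shift, only finitely many indecomposable modules occur in the modules $R^{1/p^e}$, $e\ge 1$. Similarly, a projective variety $Y$ has {\em globally finite F-representation type} (GFFRT) if only finitely many indecomposable sheaves occur in the Frobenius direct images $F^e_*\cO_Y$ (cf. [Ha]). Invariant rings of linearly reductive groups have FFRT [S-V]. The question for arbitrary reductive groups goes back to [S-V], and Raedschelders, \v{S}penko and Van den Bergh formulated it as follows ([RSV 2], Conjecture 1.3).
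\vspace{0.15cm}

{\bf Conjecture}. {\em The invariant ring of a representation of a reductive group in characteristic zero has a model whose reductions to positive characteristic all have FFRT.}
\vspace{0.15cm}

The basic test cases are the coordinate rings of flag varieties. Projective spaces and quadrics have GFFRT [Ac]. So does the Grassmannian $Gr(2,n)$ for $p\ge\max\{n-2,3\}$, where no new summands appear after the second iteration of Frobenius ([RSV 1], [RSV 2]). On a general flag variety, the summands of the first direct image are independent of $p$ for large $p$, by the work of Bezrukavnikov and Mirkovi\'c (cf. [B-M], [RSV 1]). For the higher direct images, the summands of rank one are studied in [Ra]. In the negative direction, FFRT fails for many cones over non-Fano varieties [Ma] and for a modular representation of a finite group [H-S]. These examples do not affect the Conjecture. We shall prove:
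\vspace{0.15cm}

{\bf Theorem}. {\em Assume that $p$ is odd. Let $Y$ be the variety of flags $0\subsetneq V_1\subsetneq\cdots\subsetneq V_d\subsetneq k^n$ of any fixed dimensions, where $d\ge 7$. Then there is a constant $c>0$ such that, for every $e$, the bundle $F^e_*\cO_Y$ has an indecomposable summand of rank at least $ce$.}
\vspace{0.15cm}

It follows that, in every odd characteristic, $G/B$ does not have GFFRT when $G$ is $SL_8$ or any simple group of rank at least $8$, including $E_8$. The Conjecture fails for a representation of dimension $168$ of $SL_2\times\cdots\times SL_7$. By means of small Springer resolutions, we also obtain nilpotent orbit closures without FFRT. These consequences are collected in (2.3.2). Our argument does not cover $p=2$, and it leaves the Grassmannians open.

The proof attaches to a homogeneous bundle a family of subspaces indexed by the Weyl group. We show that one application of Frobenius can perform certain elementary operations on such families (1.4). A periodic sequence of these operations produces indecomposable systems of four subspaces of unbounded dimension. The main tool is the Frobenius contraction of Littelmann and Kumar ([Li], [K-L]), whose relation to the Steinberg module is due to Donkin, Gros and Kaneda [G-K]. The operations are modelled on translation functors, and the operator in (1.2) is a form of the trigonometric Gaudin Hamiltonian (cf. [E-V]).
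\vspace{0.15cm}

{\bf Notations and convention}. From now on $p$ is odd. Unless otherwise stated, $G=SL_n$ with $n\ge 8$, $T$ is the diagonal torus, $B=TU$ is the upper triangular subgroup, and $B^-$ is its opposite. Let $\Phi$ be the root system, with simple roots $\alpha_1,\dots,\alpha_{n-1}$ and $(\alpha,\alpha)=2$. We write $\omega_\alpha$ for the fundamental weights, $\rho$ for their sum, $E_\delta,F_\delta$ $(\delta>0)$ for the root vectors, and $E_\delta^{(m)}$ for divided powers. Modules over algebraic groups are finite dimensional and rational, and $\nabla(\lambda)=\ind_{B^-}^G k_\lambda$. We put
$$\Pi:=\{\kappa\in\rho+\mathbf Z\Phi\;;\; w\kappa\le\rho\ \text{ for all } w\in W\}.$$
An element $x$ of $W=\fS_n$ is regarded as the word $x(1)\cdots x(n)$, and $W$ carries the Bruhat order. Standard facts on algebraic groups are taken from [Ja].
\vspace{0.2cm}

\begin{center}
{\bf \S 1}. {\bf Preliminaries}
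\end{center}

(1.1) {\em Homogeneous bundles and Frobenius contraction}:
For a $B$-module $V$, let $\cL(V)$ be the bundle $G\times^BV$ on $X:=G/B$. The canonical bundle is $\omega_X=\cL(k_{2\rho})$. Let $\cC_e$ be the class of $B$-modules $V$ such that $\cL(V\ot k_\rho)$ is a direct summand of a finite sum of copies of $F^e_*\omega_X$. No equivariance is required here. Thus $\cC_e$ is closed under direct summands and under tensor products with $G$-modules, and $k_\rho\in\cC_0$.
\vspace{0.15cm}

{\bf Lemma (1.1.1)}. {\em For a $B$-module $V$ there is a $B$-module $\phi V$ with weight spaces $(\phi V)_\kappa=V_{p\kappa}$, on which $E_\alpha^{(m)}$ acts as $E_\alpha^{(pm)}$ for every simple root $\alpha$. If $V\in\cC_e$, then $\phi V\in\cC_{e+1}$.}

{\em Proof}. The subscript $1$ will denote a Frobenius kernel. Identify Frobenius with $G/B\to G/G_1B\cong X$. Then $F_*\cL(V\ot k_\rho)$ is associated with the $G_1B$-module $Z=\ind_B^{G_1B}(V\ot k_\rho)$. The Steinberg module $\St$ is a $G$-module which is simple, projective and injective over $G_1$ ([Ja], II.10). Hence
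$$\St\ot\Hom_{G_1}(\St,Z)=\St\ot\Hom_{B_1}(\St,V\ot k_\rho)$$
is a direct summand of $Z$. It remains to describe $\Hom_{B_1}(\St,V\ot k_\rho)$ as a module over $B/B_1\cong B$.

The module $\St$ is freely generated over $\mathrm{Dist}(U_1)$ by a vector $v^-$ of weight $-(p-1)\rho$. Therefore $\psi\mapsto\psi(v^-)$ identifies the homomorphisms of $T$-weight $p(\kappa+\rho)$ with $V_{p\kappa}$. Since $E_\alpha^{(j)}v^-=0$ for $j\ge p$, we have
$$(E_\alpha^{(pm)}\psi)(v^-)=\sum_{0\le j<p}(-1)^j\binom{pm}{j}E_\alpha^{(pm)}\psi(v^-)=E_\alpha^{(pm)}\psi(v^-).$$
So this module is $\phi V\ot k_\rho$, with $\phi V$ as in the statement.
\vspace{0.2cm}

(1.2) {\em Endomorphisms of a contraction}:
Let $M$ be a $G$-module, and let $V$ be a $B$-module whose weights lie in $\lambda+\mathbf Z\Phi$. Define an operator $\Gamma=\Gamma(M,V,\lambda)$ on $M\ot V$ by
$$\Gamma(w\ot v)=\frac{(\kappa,\kappa)-(\lambda,\lambda)}{2}\,w\ot v-\sum_{\delta>0}F_\delta w\ot E_\delta v,\qquad v\in V_\kappa .$$
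It preserves the total weight and is triangular with respect to $\kappa$. In particular its eigenvalues lie in $\mathbf F_p$.
\vspace{0.15cm}

{\bf Lemma (1.2.1)}. {\em Let $\alpha$ be a simple root. If $(\eta,\alpha)+m\equiv 0 \bmod p$, then $E_\alpha^{(m)}\Gamma=\Gamma E_\alpha^{(m)}$ on $(M\ot V)_\eta$. In particular, $\Gamma$ induces a $B$-endomorphism of $\phi(M\ot V)$.}

{\em Proof}. We first compute in characteristic zero. Put $E=E_\alpha\ot1+1\ot E_\alpha$. The invariance of the Casimir tensor gives $[E,\sum F_\delta\ot E_\delta]=H_\alpha\ot E_\alpha$. Hence $[E,\Gamma]=-((\eta,\alpha)+1)(1\ot E_\alpha)$ in weight $\eta$. As $1\ot E_\alpha$ commutes with $E$, we obtain
$$[E^{(m)},\Gamma]=-\bigl((\eta,\alpha)+m\bigr)\,E^{(m-1)}(1\ot E_\alpha)$$
in weight $\eta$. The scalar in the definition of $\Gamma$ changes by $j(\kappa,\alpha)+j^2$ when $\kappa$ is replaced by $\kappa+j\alpha$. So the last formula comes from an identity in the tensor square of Kostant's $\mathbf Z$-form, and it holds over $k$. The second assertion follows because the $E_\alpha^{(m)}$ generate $\mathrm{Dist}(U)$.
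\vspace{0.2cm}

(1.3) {\em Arrangements}:
By an {\em arrangement} we mean a finite family of subspaces of a finite dimensional vector space. We take the sum of the subspaces as the ambient space, and we call its dimension the dimension of the arrangement. Direct sums are defined in the obvious way, and the Krull--Schmidt theorem holds.
\vspace{0.15cm}

{\bf Lemma (1.3.1)}. {\em Let $L$ be a standard Levi subgroup of $G$, possibly $G$ itself. Let $V$ be a $(B\cap L)$-module and let $\lambda$ be dominant for $L$. Assume that $V_{\lambda-m\alpha}=0$ whenever $\alpha$ is a simple root of $L$ and $m>(\lambda,\alpha)$. Then there is a $(B\cap L)$-homomorphism $V\to\nabla_L(\lambda)\ot V_\lambda$ which is the identity in weight $\lambda$.}

{\em Proof} (cf. [Ja], II.2.6). We write the proof for $L=G$; the general case is the same. Extend $\xi\in V_\lambda^*$ by zero on the other weight spaces. For $v\in V$, consider the function $bu\mapsto\lambda(b)\xi(uv)$ on $B^-U$. Let $\alpha$ be simple, and write $u=x_\alpha(t)u'$ with $u'$ in the unipotent radical of the minimal parabolic subgroup $P_\alpha$. By assumption, $\xi(uv)=\sum_m t^m\xi(E_\alpha^{(m)}u'v)$ has degree at most $(\lambda,\alpha)$ in $t$. For $m\le(\lambda,\alpha)$, the function $bx_\alpha(t)\mapsto\lambda(b)t^m$ extends to the opposite parabolic subgroup $P_\alpha^-$. Hence our function extends to $P^-_\alpha U$ for every $\alpha$. It is therefore regular in codimension one, and so on all of $G$. This defines the required homomorphism.
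\vspace{0.15cm}

Let $Q$ be a $B$-module and let $\mu$ be dominant. If $s=s_\alpha$ is a simple reflection with $sx<x$, we have a map
$$E_\alpha^{(m)}:Q_{x\mu}\to Q_{sx\mu},\qquad m=(sx\mu,\alpha).$$
The composite $Q_{x\mu}\to Q_\mu$ along a reduced expression of $x$ will be called the {\em transport}. If $Q$ is a $G$-module and none of the $sx\mu+j\alpha$ $(j>0)$ is a weight, then $E_\alpha^{(m)}$ agrees up to sign with the action of a representative $\dot s$.

Now let $V$ be a $B$-module with weights in $\Pi$. By (1.3.1) there is a homomorphism $\iota:V\to\nabla(\rho)\ot V_\rho$. We call $V$ {\em admissible} if $\iota$ is injective on $V_{x\rho}$ for every $x\in W$. In this case we define $S_x(V)\subset V_\rho$ by
$$\iota(V_{x\rho})=\nabla(\rho)_{x\rho}\ot S_x(V).$$
Equivalently, $V$ is admissible if the transports $V_{x\rho}\to V_\rho$ are injective, and $S_x(V)$ is the image of the transport. If $\delta$ is any positive root with $s_\delta y<y$, a divided power of $E_\delta$ maps $\nabla(\rho)_{y\rho}$ onto $\nabla(\rho)_{s_\delta y\rho}$. It follows that
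$$S_y(V)\subset S_x(V)\quad\text{for } x\le y.\eqno(*)$$

Write the variety of the Theorem as $Y=G/P$ with $P\supset B$. The Levi part of $P$ divides $\{1,\dots,n\}$ into at least $8$ consecutive blocks. Let $J$ be its set of simple reflections. Define $x_0\in W$ as follows: for $i\le 8$, $x_0(i)$ is the least element of the $i$-th block, and the remaining values follow in increasing order. Let $\fS_8\subset W$ permute the first eight positions. Then $x_0$ is the least element of $x_0\fS_8$, and $sx>x$ for all $s\in J$ and $x\in x_0\fS_8$. An admissible module $V$ is called {\em adapted} if $S_{sx}(V)=0$ for all such $s$ and $x$. When $P=B$, we have $x_0=1$ and this condition is empty.
\vspace{0.15cm}

{\bf Lemma (1.3.2)}. {\em If a torus $T'$ acts rationally on a finite dimensional $k$-algebra $A$, then $A$ has a complete set of primitive orthogonal idempotents fixed by $T'$.}

{\em Proof}. Take a maximal torus of the connected group $A^\times\rtimes T'$ containing $T'$. It meets $A^\times$ in a maximal torus centralized by $T'$. Every maximal torus of $A^\times$ has the form $\prod k^\times e_i$ for such a set of idempotents.
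\vspace{0.15cm}

{\bf Proposition (1.3.3)}. {\em Let $V\in\cC_e$ be adapted. If $F^e_*\cO_Y$ is a direct sum of bundles of rank $\le r$, then $(S_{x_0u}(V))_{u\in\fS_8}$ is a direct sum of arrangements of dimension $\le r$.}

{\em Proof}. {\bf (1)}: By duality, $\cL(V^*\ot k_\rho)$ is a summand of a sum of copies of $F^e_*\cO_X$. Its direct image on $Y$ is therefore a summand of a sum of copies of $F^e_*\cO_Y$. Put
$$N:=\bigl(\ind_B^P(V^*\ot k_\rho)\bigr)^*,\qquad V^\natural:=N\ot k_\rho .$$
Then $\cL(V^\natural)$ is a direct sum of bundles of rank $\le r$. Evaluation gives a $B$-homomorphism $V\to V^\natural$. We claim that $V^\natural$ has weights in $\Pi$, and that $V_{x\rho}\to V^\natural_{x\rho}$ is bijective for $x\in x_0\fS_8$.

A composition series of $V$ induces a filtration of $N$. Each non-zero factor is a highest weight module for the Levi part of $P$. It is generated by the image of a vector of some $V_\kappa$, and its highest weight $\kappa-\rho$ is dominant for $J$. If $\eta$ is a weight of this factor, then $w(\eta+\rho)\le\kappa$ for all $w\in W_J$. So $\eta+\rho$ lies in the convex hull of $W_J\kappa$, and hence in $\Pi$. If $\eta+\rho$ is the vertex $x\rho$, then $x\rho\in W_J\kappa$. Both weights are dominant for $J$, so $\kappa=x\rho$. This proves the surjectivity.

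For $s_\alpha\in J$ and $m\ge(x\rho,\alpha)$ we have $V_{x\rho-m\alpha}=0$. Indeed, this weight is either $s_\alpha x\rho$ or lies outside $\Pi$. Apply (1.3.1) to the Levi part of $P$, the module $V\ot k_{-\rho}$ and the weight $x\rho-\rho$. The resulting map factors through $N$ by Frobenius reciprocity. This proves the injectivity.

{\bf (2)}: Let $L$ be the Levi subgroup with simple roots $\alpha_1,\dots,\alpha_7$, and put $X':=Lx_0^{-1}B/B\cong L/(B\cap L)$. For a $T$-equivariant bundle $\cV$ on $X'$ and $u\in\fS_8$, consider the $\rho$-weight space of the fiber of $\cV$ at $(x_0u)^{-1}B$. Let $A_u(\cV)$ be its image in $H^0(X',\cV^*)^*$. This construction is additive in $\cV$, and $\dim A_u(\cV)\le\mathrm{rank}\,\cV$.

For $\cV=\cL(V)|_{X'}$, the weight space in question is $V_{x_0u\rho}$. The space $H^0(X',\cV^*)^*$ is the universal $L$-module generated by the fiber at $x_0^{-1}B$, whose weights lie in $\Pi$. Its $\rho$-weight space is therefore a quotient of $V_{x_0\rho}$, and by (1.3.1) it equals $V_{x_0\rho}$. The same holds for $V^\natural$. By (1), the modules $V$ and $V^\natural$ give isomorphic arrangements $(A_u)$. On the other hand, $\iota$ maps $\cL(V)$ to the trivial bundle with fiber $\nabla(\rho)\ot V_\rho$, and this identifies $(A_u)$ with $(S_{x_0u}(V))$.

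Finally, apply (1.3.2) to the endomorphism algebra of $\cL(V^\natural)|_{X'}$. It shows that this bundle is a $T$-equivariant direct sum of bundles of rank $\le r$. In each of the corresponding summands of the arrangement, the ambient space is the member $A_1$ by $(*)$. The proposition follows.
\vspace{0.2cm}

(1.4) {\em Operations on arrangements}:
Let $S=(S_x)_{x\in W}$ be an arrangement satisfying $(*)$. A simple reflection $s$ gives two new arrangements,
$$x\mapsto S_{\min(x,xs)}\quad\text{and}\quad x\mapsto S_{\max(x,xs)}.$$
They put two adjacent entries of $x$ in increasing or decreasing order before evaluating $S$. We call these operations {\em comparisons}.

Let $\mathbf E$ be a vector space with basis $\sigma,\tau$, and put $f:=\sigma+\tau$. Fix three consecutive positions, and let $a<b<c$ be the entries of $x$ in these positions. We write $S_{bca}$ for the subspace indexed by the word obtained from $x$ by placing these entries in the order $b,c,a$, and similarly for the other orders. The {\em right branching} of $S$ is the arrangement
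$$x\mapsto\begin{cases}
\sigma\ot S_{acb}+f\ot S_{bac}&\text{if the first of the three entries is }a,\\
\tau\ot S_{bca}+f\ot S_{bac}&\text{if it is }b,\\
\tau\ot S_{bca}+f\ot S_{cab}&\text{if it is }c.
\end{cases}$$
The {\em left branching} is its mirror image:
$$x\mapsto\begin{cases}
\sigma\ot S_{bac}+f\ot S_{acb}&\text{if the last of the three entries is }c,\\
\tau\ot S_{cab}+f\ot S_{acb}&\text{if it is }b,\\
\tau\ot S_{cab}+f\ot S_{bca}&\text{if it is }a.
\end{cases}$$
In each case, $W_I$ will denote the group permuting the two or three positions involved, and $I$ its set of simple roots.
\vspace{0.15cm}

{\bf Proposition (1.4.1)}. {\em Let $V\in\cC_e$ be admissible, and let $S'$ be obtained from $S(V)$ by a comparison or a branching. Then there is an admissible $V'\in\cC_{e+1}$ such that $S'$ is isomorphic to a direct summand of $S(V')$. If $S(V)$ vanishes on a coset $xW_I$, so does $S(V')$. For a comparison, $S(V')$ is the direct sum of the two comparisons attached to $s$.}

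{\em Proof}. {\bf (1)}: For a comparison, put $I=\{\alpha\}$, $\lambda=\omega_\alpha$ and $\gamma=\alpha$. For a branching, put $I=\{\alpha,\beta\}$, $\lambda=2\omega_\beta$ and $\gamma=\alpha+2\beta$. Here $(\alpha,\beta)$ is the pair $(\alpha_i,\alpha_{i+1})$ for the right branching and $(\alpha_{i+1},\alpha_i)$ for the left one. The two cases differ only in the labelling, and we treat the right branching.

Put $\mu:=\rho+\lambda-\gamma$. Then $0\le(\mu,\alpha_j)\le3$ for all $j$, so both $\mu$ and $\nu:=p\rho-\mu$ are dominant. Put
$$M:=\nabla(\lambda),\qquad Q:=M\ot V,\qquad\Gamma:=\Gamma(M,V,\rho).$$
Choose $t\in k\setminus\mathbf F_p$, and consider the operator
$$\Theta:=\Gamma(\nabla(\nu)\ot M,V,\rho)+t\,\Gamma(\nabla(\nu),Q,\mu)$$
on $\nabla(\nu)\ot Q$. Take the part of $\phi(\nabla(\nu)\ot Q)$ with weights in $\rho+\mathbf Z\Phi$, and let $V'$ be the generalized kernel of $\Theta$ in it. By (1.1.1) and (1.2.1), $V'\in\cC_{e+1}$. A weight $\kappa$ of $V'$ satisfies $pw\kappa\le p\rho+\gamma$ for all $w\in W$. The coefficients of $\gamma$ are less than $p$, so $\kappa\in\Pi$.

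{\bf (2)}: For an endomorphism $A$ of a finite dimensional space $N$, put $N[A]:=N/A^jN$ with $j\gg0$. This is an exact functor, naturally isomorphic to the generalized kernel. We shall identify $V'_{x\rho}$ with $Q_{x\mu}[\Gamma]$. In the decomposition
$$(\nabla(\nu)\ot Q)_{px\rho}=\bigoplus_\kappa\nabla(\nu)_{px\rho-\kappa}\ot Q_\kappa,$$
a summand can be non-zero only if $\kappa=x(\mu+\delta)$ with $0\le\delta\le\gamma$. Up to terms which raise $\kappa$, the operator $\Theta$ acts on this summand as
$$1\ot\Gamma+t\bigl((\mu,\delta)+\tfrac12(\delta,\delta)\bigr).$$
For a comparison and $\delta=\alpha$, the coefficient of $t$ is $1$. For a branching and $\delta=i\alpha+j\beta\ne0$, it is $i+i^2-ij+j^2\in\{1,2,4\}$. Since $p$ is odd and $\Gamma$ has eigenvalues in $\mathbf F_p$, all the diagonal blocks with $\delta\ne0$ are invertible. Let $v_x$ span $\nabla(\nu)_{x\nu}$. It follows that $q\mapsto v_x\ot q$ induces an isomorphism
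$$Q_{x\mu}[\Gamma]\cong(\nabla(\nu)\ot Q)_{px\rho}[\Theta]\cong V'_{x\rho}.$$
Moreover, the summands with $\kappa>x\mu$ vanish in the middle term.

Let $s_\epsilon$ be a simple reflection with $y=s_\epsilon x<x$, and put $m=(y\mu,\epsilon)$, $m'=(y\nu,\epsilon)$. For $q\in Q_{x\mu}$ we have
$$E_\epsilon^{(m+m')}(v_x\ot q)=E_\epsilon^{(m')}v_x\ot E_\epsilon^{(m)}q+(\text{terms with }\kappa>y\mu).$$
So our isomorphisms commute with the transports, up to non-zero scalars. Note that the transport on $Q$ commutes with $\Gamma$ by (1.2.1).

{\bf (3)}: Write $x=x'u$ with $u\in W_I$ and $x'$ minimal in $xW_I$. A weight $\kappa$ of $V$ contributes to $Q_{x\mu}$ only if $x'^{-1}\kappa\in\rho+\mathbf ZI$. Hence either $\kappa=x'v\rho$ with $v\in W_I$, or we are dealing with a branching and $\kappa=x'(\rho-\alpha-\beta)$. The diagonal entry of $\Gamma$ is $0$ in the first case and $-1$ in the second. Therefore
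$$Q_{x\mu}[\Gamma]\cong\bigoplus_{v\in W_I}M_{x'(u\mu-v\rho)}\ot V_{x'v\rho}.$$
In particular $\iota$ embeds $Q_\mu[\Gamma]$ in $K\ot V_\rho$, where $K:=(M\ot\nabla(\rho))_\mu[\Gamma]$.

If $\delta$ is a positive root outside $\mathbf ZI$, then no $u\mu+j\delta$ with $j>0$ is a weight of $M\ot\nabla(\rho)$. So, in this $G$-module, the part of the transport from $x\mu$ to $u\mu$ is given by a representative of $x'^{-1}$. Let $\ell(u,v)\subset K$ be the image of $M_{u\mu-v\rho}\ot\nabla(\rho)_{v\rho}$ under the remaining part. Then the image of the transport on $V'_{x\rho}$ is
$$\sum_{v\in W_I}\ell(u,v)\ot S_{x'v}(V).\eqno(**)$$
The spaces $\ell(u,v)$ can be computed for the Levi subgroup with simple roots $I$. Indeed, the part of $\nabla(\chi)$ with weights in $\chi+\mathbf ZI$ is the induced module of this subgroup ([Ja], II.5.21).

For a comparison, both modules are the standard module of $SL_2$. The space $K$ is the zero weight space of their tensor product, and the transport is the identity. Thus $\ell(u,1)$ and $\ell(u,s)$ are the two coordinate lines of $K$, whatever $u$ is. This proves the proposition for comparisons.

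{\bf (4)}: For a branching, the two $SL_3$-modules are the space of quadratic forms in $\xi_1,\xi_2,\xi_3$ and $\mathfrak{gl}_3/k$. The matrix units act by $e_{ij}\xi_l=-\delta_{il}\xi_j$. In the usual coordinates, $u\mu=\varepsilon_{u(1)}$, and the weight space of $v\rho$ is spanned by $e_{v(1)v(3)}$. The $\mu$-weight space of the tensor product is spanned by
$$z_0=\xi_1\xi_2\ot e_{13},\quad z_1=\xi_1\xi_3\ot e_{12},\quad z_2=\xi_2^2\ot e_{23},\quad z_3=\xi_3^2\ot e_{32}$$
and the vectors $\xi_2\xi_3\ot h$ with $h$ diagonal. We have $\Gamma z_0=0$, $\Gamma z_1=-z_0$, $\Gamma z_2=2z_0$ and
$$\Gamma(\xi_2\xi_3\ot h)=-\xi_2\xi_3\ot h-\alpha(h)z_1-\beta(h)z_2-(\alpha+\beta)(h)z_0 .$$
Solving for the eigenvectors of eigenvalue $-1$, we find that $K$ has the basis $z_0,\dots,z_3$, and that in $K$
$$\xi_2\xi_3\ot h=-\alpha(h)z_1-\beta(h)z_2-(2\alpha-\beta)(h)z_0 .$$
Put $\sigma=-2z_1$, $\tau=2z_1-z_2$ and $f=-z_2$. The transport is $1$, $e_{12}$ or $e_{12}e_{23}$ according as $u(1)=1$, $2$ or $3$. For $u(1)=1$, the words $v=123,132,213,312$ give $z_0,z_1,z_2,z_3$. The other cases are as follows.
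$$\begin{array}{c|c|l|l}
u(1)&v&\text{vector}&\text{its transport in }K\\ \hline
2&123&\xi_1^2\ot e_{13}&-2z_0\\
 &213&\xi_1\xi_2\ot e_{23}&f+z_0\\
 &231&\xi_2\xi_3\ot e_{21}&-(\tau+5z_0)\\
 &321&\xi_3^2\ot e_{31}&-z_3\\ \hline
3&132&\xi_1^2\ot e_{12}&2z_0\\
 &312&\xi_1\xi_3\ot e_{32}&-2(f+2z_0)\\
 &231&\xi_2^2\ot e_{21}&2(\tau+5z_0)\\
 &321&\xi_2\xi_3\ot e_{31}&z_3-(\tau+5z_0)
\end{array}$$
For the remaining $v$ we have $M_{u\mu-v\rho}=0$. For each $u$ the four images are linearly independent, because $p$ is odd. Hence $V'$ is admissible.

By $(*)$, all the spaces $S_v$ lie in $S_{123}$, and $S_{321}\subset S_{231}\subset S_{132}\supset S_{312}$. So, for $u(1)=1,2,3$ respectively, $(**)$ becomes
$$\begin{array}{l}
(z_0\ot S_{123})\oplus(\sigma\ot S_{132}+f\ot S_{213})\oplus(z_3\ot S_{312}),\\
(z_0\ot S_{123})\oplus(\tau\ot S_{231}+f\ot S_{213})\oplus(z_3\ot S_{321}),\\
(z_0\ot S_{132})\oplus(\tau\ot S_{231}+f\ot S_{312})\oplus(z_3\ot S_{321}).
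\end{array}$$
The decomposition $K=kz_0\oplus\mathbf E\oplus kz_3$ therefore splits $S(V')$. The middle summand is the right branching.
\vspace{0.2cm}

\begin{center}
{\bf \S 2.} {\bf Main Results}
\end{center}

(2.1) We first describe the four subspaces to be constructed. Let $H=\mathbf E^{\ot2m}$. For $1\le j\le2m$, put
$$P_j:=\sigma^{\ot(j-1)}\ot\tau\ot\mathbf E^{\ot(2m-j)},\qquad Q_j:=\sigma^{\ot(j-1)}\ot f\ot\mathbf E^{\ot(2m-j)}.$$
Let $P^{od}$ and $P^{ev}$ be the sums of the $P_j$ over odd and over even $j$. Define $Q^{od}$ and $Q^{ev}$ in the same way.
\vspace{0.15cm}

{\bf Lemma (2.1.1)}. {\em Every direct sum decomposition of $H$ which is compatible with $P^{od}$, $P^{ev}$, $Q^{od}$ and $Q^{ev}$ has a summand of dimension $\ge2m$.}

{\em Proof}. For $0\ne w\in H$, let $\mathrm{ord}(w)$ be the largest $j$ such that $w\in\sigma^{\ot(j-1)}\ot\mathbf E^{\ot(2m-j+1)}$. The non-zero vectors of $P^{od}$ and $Q^{od}$ have odd order, and those of $P^{ev}$ and $Q^{ev}$ have even order.

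Put $v_j=\sigma^{\ot(j-1)}\ot\tau^{\ot(2m-j+1)}$. Then $v_j\in P_j$, and $v_j+v_{j+1}\in Q_j$ for $j<2m$. Choose a summand in which $v_{2m}$ has a non-zero component, and let $w_j$ be the component of $v_j$ in it. Each of $w_j$ and $w_j+w_{j+1}$ is zero or has order congruent to $j$ modulo $2$. If $w_{j+1}\ne0$, its order has the opposite parity. This forces $w_j\ne0$ and $\mathrm{ord}(w_j)<\mathrm{ord}(w_{j+1})$. By descending induction, $w_1,\dots,w_{2m}$ are non-zero and have distinct orders. Hence they are linearly independent.
\vspace{0.2cm}

(2.2) We next obtain these subspaces from comparisons and branchings on $\fS_8$. Divide the eight positions into the {\em left} ones $1,2$, the {\em middle} ones $3,4,5,6$ and the {\em right} ones $7,8$. At any moment, $m_1<m_2<m_3<m_4$ denote the middle entries. They can be put in any prescribed relative order by at most $12$ comparisons: first sort them, and then follow a reduced expression. Consider the following two procedures, applied to a word $x\in\fS_8$.
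\vspace{0.12cm}

$\mathsf L$: Arrange the middle entries as $m_2m_1m_3m_4$. Perform the left branching at the positions $1,2,3$. Arrange the middle entries as $m_4m_3m_2m_1$. Put the entries at the positions $2,3$ in increasing order.
\vspace{0.12cm}

$\mathsf R$: Arrange the middle entries as $m_1m_2m_4m_3$. Perform the right branching at the positions $6,7,8$. Arrange the middle entries as $m_4m_3m_2m_1$. Put the entries at the positions $6,7$ in increasing order.
\vspace{0.12cm}

Each procedure gives two words $x',x''$, labelled by independent vectors $\ell',\ell''\in\{\sigma,\tau,f\}$. It acts on arrangements by sending $S$ to $x\mapsto\ell'\ot S_{x'}+\ell''\ot S_{x''}$. This action is a composite of at most $26$ operations of (1.4), applied to $S$ in the reverse of the order listed. The involution $x^\dagger(i):=9-x(9-i)$ interchanges $\mathsf L$ and $\mathsf R$, together with their labels.

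Call the values $6,7,8$ {\em large}. The {\em profile} of $x$ is the triple which counts the large values in the left, middle and right positions. We give names to six profiles:
$$\begin{array}{ll}
\mathbf p:\ (0,3,0),&\text{\em good}:\ (0,1,2),\ (0,2,1),\\
\mathbf q:\ (1,0,2),&\text{\em bad}:\ (1,2,0),\ (1,1,1).
\end{array}$$

{\bf Lemma (2.2.1)}. {\em Under $\mathsf L$ and $\mathsf R$, both outcomes of a good word are good, and both outcomes of a bad word are bad. For the profiles $\mathbf p$ and $\mathbf q$, the labels and the outcomes are:}
$$\begin{array}{c|ll|ll}
&\multicolumn{2}{c|}{\mathsf L}&\multicolumn{2}{c}{\mathsf R}\\ \hline
\mathbf p&\sigma:\mathbf p,&f:\text{bad}&f:\mathbf p,&\tau:\text{good}\\
\mathbf q&\tau:\mathbf q,&f:\text{good}&\sigma:\mathbf q,&f:\text{bad}
\end{array}$$

{\em Proof}. Write $1$ for a large value and $0$ for any other value.

Consider $\mathsf R$. Its last comparison does not change the profile, since $m_1$ is never large. At the branching, position $6$ carries a $1$ exactly when there are at least two large middle entries. The profile can change only for the following patterns at the positions $6,7,8$:
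$$100\mapsto(f:100,\ \tau:010),\qquad011\mapsto(\sigma:011,\ f:101).$$
Among our six profiles, the first pattern occurs for $\mathbf p$ and $(1,2,0)$. The outcomes labelled $\tau$ have the profiles $(0,2,1)$ and $(1,1,1)$. The second pattern occurs for $\mathbf q$ and $(0,1,2)$. The outcomes labelled $f$ have the profiles $(1,1,1)$ and $(0,2,1)$.

Consider $\mathsf L$. At the branching, position $3$ carries a $1$ only for the profile $\mathbf p$. In that case $001\mapsto(\sigma:001,\ f:010)$, and the second outcome has profile $(1,2,0)$. For a good word the pattern is $000$. For $\mathbf q$ and for a bad word it is $100$ or $010$, and the outcomes are $(\tau:100,\ f:010)$. The last comparison changes the profile only if position $2$ carries a $1$ and no middle entry is large. This happens just for the outcome of $\mathbf q$ labelled $f$, and it produces $(0,1,2)$.
\vspace{0.15cm}

Define an arrangement $S^0$ by $S^0_x=k$ if both $x$ and $x^\dagger$ are good, and $S^0_x=0$ otherwise.
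\vspace{0.15cm}

{\bf Proposition (2.2.2)}. {\em The arrangement $S=(\mathsf{LR})^mS^0$ has ambient space $H$, and $P^{od}$, $P^{ev}$, $Q^{od}$, $Q^{ev}$ are among its members.}

{\em Proof}. By (2.2.1) and symmetry, the condition that $x^\dagger$ is good is preserved by both procedures. Consider the words satisfying it. At every stage, the good ones have the whole space and the bad ones have the zero space. For a subspace $N$ of a space $H'$, note that
$$f\ot N+\tau\ot H'=\sigma\ot N+\tau\ot H',\qquad\tau\ot N+f\ot H'=\sigma\ot N+f\ot H'.$$
The odd tensor factors of $H$ come from $\mathsf L$ and the even ones from $\mathsf R$. Induction on $m$, using the table of (2.2.1), now gives $S_x=P^{ev}$ for the profile $\mathbf p$ and $S_x=Q^{od}$ for the profile $\mathbf q$. Both cases occur, for $x=12367845$ and $x=16234578$. For the images of these two words under $\dagger$, the roles of $\mathsf L$ and $\mathsf R$ are interchanged. They give $P^{od}$ and $Q^{ev}$.
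\vspace{0.2cm}

(2.3) We can now prove the main theorem. Let $Y$ and $x_0$ be as in (1.3), and let $l(x_0)$ be the length of $x_0$.
\vspace{0.15cm}

{\bf Theorem (2.3.1)}. {\em If $e\ge l(x_0)+28+52m$, then $F^e_*\cO_Y$ has an indecomposable direct summand of rank at least $2m$. In particular, $Y$ does not have GFFRT.}

{\em Proof}. Start from $k_\rho\in\cC_0$, and apply (1.4.1) for the comparisons along a reduced expression of $x_0$. We obtain an admissible $V\in\cC_{l(x_0)}$ such that $\dim S_{x_0}(V)=1$, and $S_x(V)=0$ unless $x\le x_0$. This module is adapted. The arrangement $(S_{x_0u}(V))_{u\in\fS_8}$ is $k$ for $u=1$ and $0$ otherwise.

From now on we use only operations in the first eight positions. By (1.4.1) they keep the module adapted. Since $x_0(1)<\cdots<x_0(8)$, they act on $(S_{x_0u})_{u}$ as the corresponding operations for $\fS_8$. They also commute with direct sums.

Put $z=53872164$, which is the longest element of its coset modulo $\fS_2\times\fS_4\times\fS_2$. By the tableau criterion, $u\le z$ if and only if the sorted left entries of $u$ are termwise $\le(3,5)$ and the sorted right entries are termwise $\ge(4,6)$. This means that $u$ and $u^\dagger$ are both good. Hence the increasing comparisons along a reduced expression of $z$ produce $S^0$, in at most $28$ steps.

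After at most $52m$ further steps we have an adapted module in $\cC_{e'}$, for some $e'\le e$, whose arrangement on $x_0\fS_8$ has $(\mathsf{LR})^mS^0$ as a direct summand. By (2.2.2) and (2.1.1), this arrangement has an indecomposable summand of dimension $\ge2m$. By (1.3.3), $F^{e'}_*\cO_Y$ has an indecomposable summand of rank $\ge2m$. Finally, $Y$ is Frobenius split [M-R], so $F^{e'}_*\cO_Y$ is a direct summand of $F^e_*\cO_Y$.
\vspace{0.2cm}

{\bf Corollary (2.3.2)}. {\em The following hold in every odd characteristic.}
\vspace{0.12cm}

(1) {\em If $G$ is $SL_8$ or a simple group of rank $\ge8$, then $G/B$ does not have GFFRT.}
\vspace{0.12cm}

(2) {\em Let $Y$ be a variety as in (2.3.1) or (1), and let $A$ be an ample line bundle on $Y$. Then $\bigoplus_{j\ge0}H^0(Y,A^j)$ does not have FFRT.}
\vspace{0.12cm}

(3) {\em The invariant ring of $SL_2\times\cdots\times SL_7$ acting on $\bigoplus_{i=1}^7\Hom(k^i,k^{i+1})$ does not have FFRT. Hence the Conjecture is false.}
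\vspace{0.12cm}

(4) {\em Let $\mathbf O\subset\mathfrak{gl}_n$ be a nilpotent orbit whose largest Jordan block has size $d\ge8$, and in which each of the sizes $1,\dots,d$ occurs. Then the coordinate ring of the normalization of $\bar{\mathbf O}$ does not have FFRT.}
\vspace{0.12cm}

{\em Proof}. {\bf (1)}: The Dynkin diagram contains $A_7$. Hence there is a Zariski locally trivial fibration $G/B\to G/P$ whose fiber $Y$ is the full flag variety of $SL_8$. The restriction of $F^e_*\cO_{G/B}$ to a fiber is a sum of copies of $F^e_*\cO_Y$. So the ranks of its indecomposable summands are unbounded.

{\bf (2)}: Call the ring $R$. The part of $R^{1/p^e}$ of integral degree is $\bigoplus_{j}H^0(Y,F^e_*\cO_Y\ot A^j)$. An indecomposable summand $\cV$ of $F^e_*\cO_Y$ gives the summand $\bigoplus_jH^0(Y,\cV\ot A^j)$. This is an indecomposable graded module of the same rank as $\cV$.

{\bf (3)}: The locus where all seven maps are injective has complement of codimension $2$. It is a principal $GL_1\times\cdots\times GL_7$-bundle over the full flag variety $Y$ of $k^8$. So the invariant ring is $R=\bigoplus_{A\in\mathrm{Pic}\,Y}H^0(Y,A)$. As in (2), an indecomposable summand $\cV$ of $F^e_*\cO_Y$ gives a summand $\bigoplus_AH^0(Y,\cV\ot A)$ of $R^{1/p^e}$ of the same rank. It is indecomposable as a $\mathrm{Pic}\,Y$-graded module. Applying (1.3.2) to its endomorphisms of total degree zero, we see that it is also indecomposable for the usual grading. Thus $R$ does not have FFRT.

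By Kempf's vanishing theorem, these rings are the reductions of a $\mathbf Z$-form of the invariant ring in characteristic zero. Any other model becomes isomorphic to this one over a larger finitely generated base ring. So every model has a reduction without FFRT.

{\bf (4)}: Let $Y$ be the variety of flags of the same type as $(\ker x^j)_{0<j<d}$, where $x\in\mathbf O$. The Springer map $T^*Y\to\bar{\mathbf O}$ is an isomorphism over $\mathbf O$. Its fiber over a point of an orbit $\mathbf O'$ has dimension at most $\frac12(\dim\mathbf O-\dim\mathbf O')$ (cf. [Sp]).

The Jordan types in the boundary are obtained by successively moving boxes of the Young diagram downwards. A move from row $i$ to row $j$ lowers the dimension by $2(j-i)$. By our assumption, the first move cannot have $j=i+1$. Hence the boundary of $\mathbf O$ has codimension $\ge4$, and its inverse image in $T^*Y$ has codimension $\ge2$.

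Suppose that the ring has FFRT. Then there is an $r$ such that every $F^e_*\cO_{\mathbf O}$ is a direct sum of bundles of rank $\le r$. The corresponding idempotents extend across codimension $2$, so the same is true of $F^e_*\cO_{T^*Y}$. The restriction of this bundle to the zero section is graded by the degree along the fibers, and its part of degree zero is $F^e_*\cO_Y$. This contradicts (2.3.1).
\vspace{0.2cm}

{\bf Example (2.4)}. Let $Y$ be the full flag variety of $k^8$, which has dimension $28$. Here $x_0=1$. So, in every odd characteristic, $F_*^{28+52m}\cO_Y$ has an indecomposable summand of rank at least $2m$. The smallest nilpotent orbit covered by (2.3.2) is the orbit of Jordan type $[8,7,6,5,4,3,2,1]$ in $\mathfrak{gl}_{36}$.

\end{document}
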